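\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\Gh}{\widehat\Gamma_h}
\newcommand{\calE}{\mathcal E}
\newcommand{\calB}{\mathcal B}
\newcommand{\calR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Linear finite elements for mean curvature flow]{Convergence of piecewise linear finite element schemes for the mean curvature flow of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Dziuk's semidiscrete scheme for the mean curvature flow of closed surfaces in $\mathbb R^3$ converges with piecewise linear elements. The earlier proofs for this scheme need polynomial degree at least three. Starting from any quasi-uniform inscribed triangulation, the $L^2$ errors of the distance and of the normal have the optimal orders $h^2$ and $h$. These bounds hold as long as the flow is smooth and the computed mesh stays regular, and the mesh does stay regular on a time interval independent of $h$. The proof rests on a discrete $H^2$ stability estimate, which pairs a broken gradient with a continuous vector field. Pairing the face normals with a continuous field through an element-wise stabilization gives a second piecewise linear scheme. It converges with the same orders on every interval on which the flow is smooth, with no assumption on the computed mesh.
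\end{abstract}

\maketitle

\section{Introduction}

We consider smooth, closed, connected, embedded surfaces $\G(t)\subset\mathbb R^3$ whose velocity $v$ is the mean curvature vector:
\begin{subequations}\label{mcf}
\begin{align}
v&=\Delta_{\G(t)}\,\mathrm{id}\quad\text{on }\G(t),\quad 0\le t\le T,\\
\G(0)&=\G_0 .
\end{align}
\end{subequations}
Dziuk \cite{Dz91} discretized \eqref{mcf} by a polyhedral surface $\G_h(t)$ whose vertices $X_i(t)$ move according to
\begin{equation}\label{dz}
\int_{\G_h(t)}\dot X\cdot\varphi+\int_{\G_h(t)}\nabla_{\G_h}\mathrm{id}:\nabla_{\G_h}\varphi=0
\end{equation}
for all continuous piecewise linear vector fields $\varphi$. Whether this scheme converges for closed surfaces is a long-standing question; see \cite{DDE,KLL,Li21,BL}. The first part of the paper gives a positive answer, and the second part treats a stabilized variant. The related results known to us fall into three groups.

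\begin{itemize}
\item \emph{Curves, graphs and surfaces of revolution.} Linear elements converge for closed curves \cite{Dz94,YC}, for graphs \cite{DDE}, and for a scheme for axisymmetric tori \cite{BDN}. These proofs use the one-dimensional or scalar structure of the problem.

\item \emph{Dziuk's scheme with curved elements.} For closed surfaces, Li \cite{Li21} proved convergence of the semidiscrete scheme for degree at least six. Bai and Li \cite{BL} reached degree three, including a time discretization, by comparing the computed surface with its projection onto the exact one. Theirs is the closest earlier work, and we use the same projection. The original scheme, with flat triangles, is not covered.

\item \emph{Other schemes for closed surfaces.} Kov\'acs, Li and Lubich \cite{KLL} evolve the normal and the curvature as independent unknowns, and prove convergence for degree at least two. The schemes of \cite{BGN,EF} improve the mesh by a tangential motion. We know of no convergence proof for any of these schemes with linear elements on general closed surfaces.
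\end{itemize}

The linear case has a specific difficulty. The discrete curvature of an inscribed polyhedron need not converge in $L^2$ \cite{HPW}. In addition, the tangential velocity in \eqref{dz} is only bounded by $O(h)$ and may oscillate from vertex to vertex. It can therefore change the shape of a triangle at a rate of order one, so the mesh cannot be treated as a small perturbation of a known one. Our results are the following.

\begin{itemize}
\item[(1)] Scheme \eqref{dz} converges with optimal orders for as long as its mesh is shape-regular and quasi-uniform (Theorem~\ref{main}). Loss of mesh quality is thus the only way in which it can fail during the smooth evolution.

\item[(2)] The mesh keeps its quality up to a time $T_*>0$ independent of $h$. On $[0,T_*]$ the convergence of \eqref{dz} is unconditional.

\item[(3)] If the velocity is projected onto a stabilized normal, the mesh keeps its quality, and the same error bounds hold, on all of $[0,T]$ (Theorem~\ref{mainS}).

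\item[(4)] The initial polyhedron is simply inscribed in $\G_0$. No symmetry of the mesh and no special projection of the data are required.
\end{itemize}
We do not prove that $T_*=T$ for \eqref{dz}, and we treat only the spatial discretization.

The element-wise stabilization and the form of our discrete $H^2$ estimate are modelled on the work of Chen, Pani and Qiu \cite{CPQ} on clamped plates. They measure second derivatives of a $C^0$ finite element function by pairing its gradient with a more regular field. The element-wise mismatch is weighted by a negative power of $h$, and the field is controlled as a one-form by its divergence and curl. On a surface, with $L_h$ the discrete version of $1-\Delta_\G$, this takes the form
\[
\|W\|_{H^1}^2+h^{-2}\|W-\nabla w\|_{L^2}^2\le C\|L_hw\|_{L^2}^2
\]
for a continuous field $W$ (Theorem~\ref{H2}). We show that the distortion rate of the mesh is bounded by a mismatch of the same kind, namely $h^{-2}$ times the squared distance between the face normals and the exact normal. Inverse inequalities alone give a borderline bound for its time integral. The inequality above supplies the missing gain.

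Section~\ref{s2} states the two schemes. Section~\ref{s3} proves the stability and error estimates for Dziuk's scheme, Section~\ref{s4} treats the stabilized scheme, and Section~\ref{s5} concludes.

\section{Two finite element schemes for the mean curvature flow}\label{s2}

Let $d(x,t)$ be the signed distance to $\G(t)$. It is smooth in a fixed tubular neighbourhood, where we set
\[
n=\nabla d,\qquad P=I-n\otimes n,\qquad \pi=x-dn,\qquad v=-(\partial_td)\,n .
\]
We have $n\circ\pi=n$ and $(D^2d)\,n=0$, and \eqref{mcf} is equivalent to
\begin{equation}\label{dist}
\partial_td=\Delta d\quad\text{on }\G(t).
\end{equation}
The flow map of $v$ is denoted by $\Phi_t$, so that $\Phi_t(\G_0)=\G(t)$.

A polyhedral surface is called \emph{$\Lambda$-regular} if each of its triangles has diameter at most $\Lambda h$ and inradius at least $h/\Lambda$. We assume that $\G_h(0)$ is $\Lambda_0$-regular, that its vertices lie on $\G_0$, and that $\pi(\cdot,0)$ maps it homeomorphically onto $\G_0$. The connectivity and the number $h$ do not change in time. We write $K$ for triangles, $F$ for edges, $i,j$ for vertices, and $X_{ij}=X_j-X_i$. The piecewise constant unit normal $n_h$ of $\G_h(t)$ has the orientation of $n$ at $t=0$.

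Let $S_h$ be the space of continuous piecewise linear functions and $I_h$ the nodal interpolation. Elements of $S_h$ are identified with their nodal values, and a dot denotes the time derivative of these values. Put
\[
m_h(w,\psi)=\int_{\G_h(t)}w\psi,\qquad a_h(w,\psi)=\int_{\G_h(t)}\nabla_{\G_h}w\cdot\nabla_{\G_h}\psi ,
\]
and use the same symbols for vector fields. The discrete curvature vector $V\in S_h^3$ is defined by
\begin{equation}\label{V}
m_h(V,\varphi)=-a_h(\mathrm{id},\varphi)=-\int_{\G_h}\dv_{\G_h}\varphi\qquad\forall\varphi\in S_h^3 .
\end{equation}
Dziuk's scheme \eqref{dz} reads
\begin{equation}\label{D}
\dot X_i=V_i .
\end{equation}
The stabilized scheme first computes $\nu\in S_h^3$ from
\begin{subequations}\label{S}
\begin{equation}\label{Sa}
a_h(\nu,\varphi)+h^{-1}m_h(\nu-n_h,\varphi)=0\qquad\forall\varphi\in S_h^3,
\end{equation}
and then moves the vertices by
\begin{equation}\label{Sb}
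\dot X_i=(V_i\cdot\bar\nu_i)\,\bar\nu_i,\qquad \bar\nu_i=\nu_i/|\nu_i| .
\end{equation}
\end{subequations}
Both schemes are systems of ordinary differential equations. Their right-hand sides are smooth while the triangles are nondegenerate and, for \eqref{S}, $\nu_i\ne0$.

For $\Lambda>\Lambda_0$, let $T_h(\Lambda)$ be the supremum of the times $t\le T$ up to which the scheme has a solution with $\Lambda$-regular polyhedra. The notation $x\lesssim y$ means $x\le Cy$, where $C$ depends only on $\Lambda$ and on the flow on $[0,T]$. Throughout, $h\le h_0$ for a sufficiently small $h_0$ with the same dependence.

\subsection{Motivation of the scheme \eqref{S}}
Let $\theta$ be the size of $n_h-n$. Lemma~\ref{vel} shows that the tangential part of $V$ is $O(\theta^2/h)$. Since $\theta$ is at best of order $h$, differences of this part along an edge can be comparable to the length of the edge. Equation \eqref{Sa} replaces $n_h$ by a continuous field that varies on the longer scale $h^{1/2}$. Moving the vertices along this field suppresses the oscillating tangential motion. The normal velocity changes only by terms that are quadratic in the tilt, so no accuracy is lost.

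\section{Analysis of Dziuk's scheme}\label{s3}

\subsection{Stability estimates}
Let $\Gh$ be a $2\Lambda$-regular polyhedron with vertices $Y_i\in\G=\G(t)$, mapped homeomorphically onto $\G$ by $\pi$. Functions on $\Gh$, including those in $S_h$, are transported to $\G$ by $\pi$. From now on norms and gradients refer to $\G$ unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm. We set
\[
m(w,\psi)=\int_\G w\psi,\qquad a(w,\psi)=\int_\G\nabla w\cdot\nabla\psi,\qquad A=a+m .
\]
Let $R_h$ be the $A$-orthogonal projection onto $S_h$. Define $L_h:S_h\to S_h$ by $m(L_hw,\psi)=A(w,\psi)$ for all $\psi\in S_h$. We use three known facts, with constants uniform in $t\in[0,T]$.

\begin{itemize}
\item[(F1)] (\cite{DE,Dem}.) The metrics of $\Gh$ and $\G$ differ by a relative error $O(h^2)$, and the tangential gradients on the two surfaces differ by $O(h)|\nabla w|$. The function $q=d|_{\Gh}$ satisfies $|q|+h|\nabla q|\lesssim h^2$. The usual inverse and interpolation estimates hold, and
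\[
\|w-R_hw\|+h\|w-R_hw\|_{H^1}\lesssim h^k\|w\|_{H^k},\qquad k=1,2 .
\]
The Cl\'ement operator $C_h$ satisfies $\|C_hw\|\lesssim\|w\|$ and $\|w-C_hw\|+h\|C_hw\|_{H^1}\lesssim h\|w\|_{H^1}$.

\item[(F2)] (\cite[Section 3]{Dem}, after \cite{RS}.) $\|R_hw\|_{W^{1,\infty}}\lesssim\|w\|_{W^{1,\infty}}$, with no logarithmic factor.

\item[(F3)] (\cite{DE}.) If the points of $\G(t)$ move with a Lipschitz velocity $\beta$, and the dot is the material derivative, then
\begin{align*}
\tfrac{d}{dt}m(w,\psi)&=m(\dot w,\psi)+m(w,\dot\psi)+\int_\G(\dv\beta)\,w\psi,\\
\tfrac{d}{dt}a(w,\psi)&=a(\dot w,\psi)+a(w,\dot\psi)+\int_\G\calB(\beta)\nabla w\cdot\nabla\psi,
\end{align*}
where $\calB(\beta)=(\dv\beta)I-\nabla\beta-\nabla\beta^{\mathsf T}$ acts on tangent vectors.
\end{itemize}
In \cite{Dem}, (F2) is proved for the $a$-orthogonal projection $R_h^0$ that preserves mean values. The two versions are equivalent: $\|(R_h-R_h^0)w\|_{H^1}\le\|w-R_h^0w\|\lesssim h\|w\|_{H^1}$, and an inverse estimate applies.

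\begin{thm}\label{H2}
For every $w\in S_h$ there is $W\in S_h^3$ with $\|W\|\lesssim\|w\|_{H^1}$ and
\begin{equation}\label{H2a}
\|W\|_{H^1}^2+h^{-2}\|W-\nabla w\|^2\lesssim\|L_hw\|^2 .
\end{equation}
Consequently,
\begin{equation}\label{H2b}
\|\nabla w\|_{L^\infty}^2\lesssim h^{-1}\|w\|_{H^1}\|L_hw\| .
\end{equation}
\end{thm}

\begin{rem}
Inequality \eqref{H2a} is a surface counterpart of \cite[Theorem 3.1]{CPQ}. Linear elements have no element-wise Laplacian, so the divergence is supplied by $L_h$. The comparison with a continuous problem in the proof is classical; see \cite{HR}.
\end{rem}

\begin{proof}
Let $\chi-\Delta_\G\chi=L_hw$, so that $w=R_h\chi$. Regard $\eta=\nabla\chi$ as a one-form. It satisfies $\curl\eta=0$ and $\dv\eta=\chi-L_hw$. With the covariant derivative $D$ and the Gauss curvature $\mathcal K$, the Hodge--Laplace identity reads
\[
\|D\eta\|^2=\|\dv\eta\|^2+\|\curl\eta\|^2-\int_\G\mathcal K|\eta|^2 .
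\]
Since $\|\chi\|_{H^1}\le\|L_hw\|$, it gives $\|\eta\|_{H^1}\lesssim\|L_hw\|$. By (F1), $\|\eta-\nabla w\|\lesssim h\|L_hw\|$. Hence $W=C_h\eta$ satisfies \eqref{H2a}. The inverse estimate $h\|L_hw\|\lesssim\|w\|_{H^1}$ yields $\|W\|\lesssim\|\eta\|\lesssim\|w\|_{H^1}$.

An inverse estimate and Ladyzhenskaya's inequality give
\[
\|W\|_{L^\infty}^2\lesssim h^{-1}\|W\|_{L^4}^2\lesssim h^{-1}\|W\|\,\|W\|_{H^1}\lesssim h^{-1}\|w\|_{H^1}\|L_hw\| .
\]
The field $W-\nabla_{\Gh}w$ is piecewise polynomial. Its $L^2$ norm is $\lesssim h\|L_hw\|$, by \eqref{H2a}, (F1) and $\|w\|_{H^1}\le\|L_hw\|$. Therefore
\[
\|W-\nabla_{\Gh}w\|_{L^\infty}^2\lesssim\|L_hw\|^2\lesssim h^{-1}\|w\|_{H^1}\|L_hw\| ,\]
and \eqref{H2b} follows.
\end{proof}

We now turn to the computed surface, for $t<T_h(\Lambda)$. Put
\[
u_i=d(X_i,t),\qquad Y_i=\pi(X_i,t),\qquad n_i=n(X_i,t),\qquad P_i=I-n_i\otimes n_i .
\]
Then $X_i=Y_i+u_in_i$. The values $u_i$ define $u\in S_h$, with $u(0)=0$, and the points $Y_i$ define $\Gh$. Functions on $\G_h$ and $\Gh$ are identified through barycentric coordinates. Expressions such as $PV$ or $V\cdot n$ denote the finite element functions with nodal values $P_iV_i$ or $V_i\cdot n_i$. We introduce
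\begin{gather*}
\theta|_K=h+h^{-1}\max_{i,j\in K}|u_j-u_i|,\qquad \rho|_K=\max_K|u|+\theta^2,\\
\Theta=\|\theta\|_{L^\infty},\qquad \kappa=h^{-2}\Theta^2\ge1,\qquad \calE=\|u\|+\Theta\|\theta\| .
\end{gather*}
Thus $\theta$ is comparable to $h+|\nabla u|$, and $h^2+\|\rho\|\lesssim\calE$. In an estimate at an edge or a vertex, $\theta$ stands for its maximum over the adjacent triangles. This changes $L^p$ norms only by a constant.

In the lemmas below we assume that, from time $0$ up to the current time,
\begin{equation}\label{A}
\|u\|_{L^\infty}\le h,\qquad \Theta\le c_0,\qquad \calE\le h .
\end{equation}
Here $c_0\le1$ is a small constant depending only on $\Lambda$ and the flow. The proof of Theorem~\ref{main} will remove this assumption. Since
\begin{equation}\label{edge}
X_{ij}=Y_{ij}+(u_j-u_i)n_i+u_j(n_j-n_i),
\end{equation}
the polyhedron $\Gh$ is $2\Lambda$-regular. By continuity in time, $\pi$ preserves orientation on each triangle of $\Gh$ and has degree one. It is therefore a homeomorphism, and (F1)--(F3) apply.

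For an edge $F=K\cap K'$ of $\G_h$, let $s_F$ be the sum of the outward unit conormals of $K$ and $K'$. Because the triangles are flat, every continuous, piecewise smooth vector field $\zeta$ satisfies
\begin{equation}\label{div}
\int_{\G_h}\dv_{\G_h}\zeta=\sum_F\int_Fs_F\cdot\zeta .
\end{equation}

\begin{lem}\label{geo}
Under \eqref{A}, $\pi$ maps $\G_h$ homeomorphically onto $\G$, and
\begin{subequations}
\begin{gather}
|n_h-n|\lesssim\theta\ \text{ on }\G_h,\qquad |s_F|\lesssim\theta,\qquad |P_is_F|\lesssim\theta^2\quad(i\in F),\label{geo1}\\
|(m_h-m)(w,\psi)|\lesssim\int_\G\rho|w||\psi|,\qquad |(a_h-a)(w,\psi)|\lesssim\int_\G\rho|\nabla w||\nabla\psi|,\label{geo2}\\
|\nabla(d|_{\G_h}-u-q)|\lesssim h\rho .\label{geo3}
\end{gather}
\end{subequations}
\end{lem}

\begin{proof}
Taylor's formula gives $n_i\cdot X_{ij}=u_j-u_i+O(h^2)=O(h\theta)$. By shape regularity, the component of $n_i$ in the plane of an adjacent triangle is $O(\theta)$. Continuity in time fixes the sign of $n_h$, so $|n_h-n|\lesssim\theta$. The degree argument above then applies to $\G_h$ as well.

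With a suitably oriented unit tangent $\tau$ of $F$, we have $s_F=\tau\times(n_h|_K-n_h|_{K'})$. Both normals are unit vectors within $O(\theta)$ of $n_i$. Their difference is therefore $O(\theta)$, and its component along $n_i$ is $O(\theta^2)$. Moreover $\tau\cdot n_i=O(\theta)$. The cross product of two vectors orthogonal to $n_i$ is annihilated by $P_i$. This proves \eqref{geo1}.

From \eqref{edge}, $n_i\cdot Y_{ij}=O(h^2)$ and $h\le\theta$, we obtain $|X_{ij}|^2-|Y_{ij}|^2=O(h^2\rho)$. The metric of a triangle depends linearly on its squared edge lengths. Together with (F1), this gives \eqref{geo2}.

Let $x$ and $y$ be corresponding points of a triangle of $\G_h$ and of $\Gh$. The function in \eqref{geo3} is $d(x)-u-d(y)$, which vanishes at the vertices. Its second derivatives in barycentric coordinates are
\[
D^2d(x)(X_{ij},X_{ik})-D^2d(y)(Y_{ij},Y_{ik}).
\]
We have $|x-y|\le\rho$ and $D^2d(x)\,n_i=O(h)$. By \eqref{edge}, $D^2d(x)(X_{ij}-Y_{ij})=O(h\rho)$. These second derivatives are thus $O(h^2\rho)$, and \eqref{geo3} follows by interpolation and scaling.
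\end{proof}

\begin{lem}\label{vel}
Under \eqref{A}, the scheme \eqref{D} satisfies, for $p=2,\infty$,
\begin{equation}\label{H}
\begin{gathered}
\|V\|_{L^p}+\|\dot X\|_{L^p}\lesssim h^{-1}\|\theta\|_{L^p},\qquad
\|PV\|_{L^p}+\|P\dot X\|_{L^p}\lesssim h^{-1}\Theta\|\theta\|_{L^p},\\
\|(\dot X-V)\cdot n\|\lesssim h^{-1}\Theta\,\calE .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Since $\dot X=V$, only the bounds on $V$ need proof. Let $M$ be the mass matrix of $\G_h$ and $M_0$ the lumped mass matrix. The spectrum of $M_0^{-1}M$ lies in $[\frac14,1]$, and each row of $(I-M_0^{-1}M)^k$ has $O(k^2)$ nonzero entries. The Neumann series therefore shows that $h^2M^{-1}$ is bounded on $\ell^2$ and on $\ell^\infty$.

By \eqref{V} and \eqref{div},
\[
\sum_jM_{ij}V_j=-g_i,\qquad g_i=\tfrac12\sum_{F\ni i}|F|\,s_F ,
\]
and \eqref{geo1} gives $|g_i|\lesssim h\theta$ and $|P_ig_i|\lesssim h\theta^2$. The bound on $V$ follows. Next,
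\[
\sum_jM_{ij}P_jV_j=-P_ig_i+\sum_jM_{ij}(P_j-P_i)V_j .
\]
Hence $\|PV\|_{L^p}\lesssim h^{-1}\|\theta^2\|_{L^p}+h\|V\|_{L^p}\lesssim h^{-1}\Theta\|\theta\|_{L^p}$.
\end{proof}

Up to the last step of the proof of Theorem~\ref{main}, the law of motion enters only through \eqref{H}. We record two consequences. First,
\begin{equation}\label{udot}
\dot u_i=\dot X_i\cdot n_i+\partial_td(X_i,t),\qquad\text{so}\qquad\|\dot u\|_{L^\infty}\lesssim h^{-1}\Theta=\kappa^{1/2}.
\end{equation}
Second, the vector $b_i=\dot Y_i-v(Y_i,t)$ is tangent to $\G$, because $Y_i(t)\in\G(t)$. Differentiating $Y_i=\pi(X_i,t)$ gives
\begin{equation}\label{bi}
b_i=P_i\dot X_i+O\big(|u_i|(1+|\dot X_i|)\big).
\end{equation}
Let $b_h\in S_h^3$ have the nodal values $b_i$. Then \eqref{A} and \eqref{H} imply
\begin{equation}\label{bh}
\|b_h\|_{L^\infty}\lesssim h\kappa,\qquad h\|b_h\|\lesssim\calE .
\end{equation}

Points with fixed barycentric coordinates on $\Gh$ project to points of $\G(t)$ that move with a Lipschitz velocity $\beta=v+b$, where $b$ is tangential. The material derivative for $\beta$ agrees with the dot on $S_h$. As functions of $y\in\Gh$,
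\[
\beta=\partial_t\pi(y)+D\pi(y)(I_hv+b_h),\qquad \dot q=\partial_td(y)+n(y)\cdot(I_hv+b_h).
\]
Both $b-b_h$ and $\dot q$ vanish at the vertices. On a flat triangle $K$, their second derivatives are $\lesssim1+h^{-1}\max_K|b_h|$. Hence
\begin{equation}\label{bq}
|b-b_h|+|\dot q|+h|\nabla(b-b_h)|+h|\nabla\dot q|\lesssim h^2+h\max_K|b_h|\quad\text{on }K.
\end{equation}
In particular, $\|\nabla\beta\|_{L^\infty}\lesssim\kappa$.

The vertices should be compared not with $\G$ itself, but with the heights
\[
z=-R_hq\in S_h .
\]
This corrector absorbs the inconsistency of the discrete curvature. Time derivatives of Ritz projections on smoothly moving meshes are estimated in \cite{DE}. Here the mesh velocity is rough, and an additional cancellation is needed.

\begin{lem}\label{corr}
Under \eqref{A} and \eqref{H},
\[
\|z\|+h\|z\|_{W^{1,\infty}}\lesssim h^2,\qquad \|\dot z\|\lesssim\calE .
\]
\end{lem}

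\begin{proof}
Let $r=z+q=q-R_hq$. By (F1) and (F2), $\|r\|+h\|r\|_{W^{1,\infty}}\lesssim h^2$, which gives the first claim.

Put $B=h+\|b_h\|$, so that $hB\lesssim\calE$ by \eqref{bh}. By \eqref{bq},
\[
\|\dot q\|+h\|\nabla\dot q\|\lesssim hB,\qquad \|b\|+\|\nabla(b-b_h)\|+h\|\nabla\beta\|\lesssim B .
\]
It suffices to prove $\|\dot r\|\lesssim hB$. Take $\chi$ with $\|\chi\|_{H^2}\le1$ and set $\chi_h=R_h\chi$. By elliptic regularity and duality, it is enough to show that $|A(\dot r,\chi)|\lesssim hB$.

Since $\dot z\in S_h$, we have $|A(\dot r,\chi-\chi_h)|=|A(\dot q,\chi-\chi_h)|\lesssim hB$. Differentiating $A(r,\psi)=0$ for $\psi\in S_h$ with fixed nodal values gives, by (F3),
\[
A(\dot r,\chi_h)=-\int_\G\calB(\beta)\nabla r\cdot\nabla\chi_h-\int_\G(\dv\beta)\,r\chi_h .
\]
The last integral is $\lesssim\|\nabla\beta\|\,\|r\|\,\|\chi_h\|_{L^\infty}\lesssim hB$. In the first integral, replacing $\chi_h$ by $\chi$ costs
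\[
\|\nabla\beta\|\,\|\nabla r\|_{L^\infty}\|\nabla(\chi-\chi_h)\|\lesssim hB .
\]
The tensor $\calB(v)$ is smooth, so after an integration by parts it contributes $O(\|r\|)=O(h^2)$.

For the tangential field $b$ we use the identity
\begin{equation}\label{null}
\int_\G\calB(b)\nabla r\cdot\nabla\chi=\int_\G(b\cdot\nabla r)\,\Delta_\G\chi-a(r,b\cdot\nabla\chi).
\end{equation}
For smooth $r$ and $\chi$, it follows by integrating $\dv((\nabla r\cdot\nabla\chi)\,b)$ and using the symmetry of the covariant Hessians. It extends by density to $r\in H^1$ and $\chi\in H^2$. The first term on the right of \eqref{null} is $\lesssim hB$.

In the second term we exchange $\nabla\chi$ for the continuous piecewise linear field $W=C_h\nabla\chi$. With $\psi=I_h(b_h\cdot W)$,
\[
b\cdot\nabla\chi-\psi=(b-b_h)\cdot\nabla\chi+b_h\cdot(\nabla\chi-W)+(b_h\cdot W-\psi).
\]
The $L^1$ norms of the gradients of these three terms are bounded, up to constants, by
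\[
\|b-b_h\|_{H^1},\qquad h\|\nabla b_h\|+\|b_h\|,\qquad h\|\nabla b_h\|\,\|\nabla W\| ,
\]
respectively. Each of these is $\lesssim B$. Hence $|a(r,b\cdot\nabla\chi-\psi)|\lesssim hB$. Finally, $A(r,\psi)=0$ gives
\[
|a(r,\psi)|=|m(r,\psi)|\lesssim h^2\|b_h\|_{L^\infty}\lesssim hB .\qedhere
\]
\end{proof}

\subsection{Error estimates}
Define the error $e=u-z\in S_h$. By Lemma~\ref{corr},
\begin{equation}\label{Te}
\Theta\lesssim h+\|\nabla e\|_{L^\infty},\qquad \|\nabla e\|_{L^\infty}\lesssim\Theta,\qquad \|\theta\|\lesssim h+\|\nabla e\| .
\end{equation}
Since $\Theta\le1$ and $h\|\nabla e\|_{L^\infty}\lesssim\|\nabla e\|$, it follows that
\begin{equation}\label{Ee}
\calE\lesssim h^2+\|e\|_{H^1}.
\end{equation}

\begin{lem}\label{erreq}
Under \eqref{A} and \eqref{H},
\begin{equation}\label{err}
\dot e+L_he=\calR,\qquad \|\calR\|\lesssim\kappa^{1/2}\big(h^2+\|e\|_{H^1}\big).
\end{equation}
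\end{lem}

\begin{proof}
Fix $\psi\in S_h$. In this proof, $\simeq$ denotes equality up to $O(h^{-1}\Theta\,\calE\|\psi\|)$. Recall that $h^{-1}\Theta\ge1$. We test \eqref{V} with $\varphi=I_h(\psi n)$.

On the left of \eqref{V}, neighbouring vertices satisfy
\[
V_j\cdot n_i=V_j\cdot n_j+O(h^2|V_j|+h|P_jV_j|).
\]
By \eqref{H} and \eqref{udot},
\begin{equation}\label{e1}
m_h(V,\varphi)\simeq m_h(V\cdot n,\psi)\simeq m_h(\dot u,\psi)-m_h(I_h\partial_td,\psi).
\end{equation}

On the right, let $\zeta=\varphi-\psi n$. It vanishes at the vertices. Along an edge $F\ni i$ we have $(\psi n)''=2\psi'n'+\psi n''$ and $n_i\cdot n'=O(h)$. Thus
\[
|\zeta|\lesssim h\max_F|\psi|,\qquad |n_i\cdot\zeta|\lesssim h^2\max_F|\psi| .
\]
By \eqref{geo1}, $|s_F\cdot\zeta|\lesssim h\theta^2\max_F|\psi|$. Then \eqref{div} shows that $\int_{\G_h}\dv_{\G_h}\zeta\simeq0$. Moreover,
\[
\dv_{\G_h}(\psi n)=\nabla_{\G_h}d\cdot\nabla_{\G_h}\psi+\psi\big(\Delta d-D^2d(n_h,n_h)\big).
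\]
Since $(D^2d)\,n=0$, we have $D^2d(n_h,n_h)=O(\theta^2)$. Since $|d|\lesssim\rho$ on $\G_h$, \eqref{dist} gives $\Delta d-I_h\partial_td=O(\rho)$ there. Combining these facts with \eqref{V} and \eqref{e1}, we obtain
\[
m_h(\dot u,\psi)+a_h(d,\psi)\simeq0 .
\]

We now pass to $\G$. By \eqref{geo2} and \eqref{udot}, $m_h(\dot u,\psi)\simeq m(\dot u,\psi)$. By \eqref{geo2}, \eqref{geo3} and $|\nabla(u+q)|\lesssim\theta$,
\[
|a_h(d,\psi)-a(u+q,\psi)|\lesssim\Theta\|\rho\|\,\|\nabla\psi\|\lesssim h^{-1}\Theta\,\calE\|\psi\| .
\]
The definition of $z$ gives
\[
a(u+q,\psi)=A(e,\psi)-m(u+q,\psi)\simeq A(e,\psi).
\]
Lemma~\ref{corr} gives $m(\dot u,\psi)\simeq m(\dot e,\psi)$. Hence $\|\dot e+L_he\|\lesssim\kappa^{1/2}\calE$, and \eqref{Ee} completes the proof.
\end{proof}

We can now state the main result. Put $\eps=|\log h|^{-1/2}$.

\begin{thm}\label{main}
Let $\G_h(t)$ be computed by Dziuk's scheme \eqref{D}.
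\begin{itemize}
\item[(a)] For every $\Lambda>\Lambda_0$ there are $C$ and $h_0>0$ with the following property. If $h\le h_0$ and $0\le t<T_h(\Lambda)$, then $\pi$ maps $\G_h(t)$ homeomorphically onto $\G(t)$, and
\begin{subequations}\label{est}
\begin{align}
\|d(\cdot,t)\|_{L^2(\G_h(t))}+h\|n_h-n\|_{L^2(\G_h(t))}&\le Ch^2,\label{est1}\\
\|n_h-n\|_{L^\infty(\G_h(t))}&\le C\min\{ht^{-1/2},\eps\},\label{est2}\\
\max_i|X_i(t)-\Phi_t(X_i(0))|&\le Ch.\label{est3}
\end{align}
\end{subequations}
\item[(b)] There is $T_*>0$, depending only on $\Lambda_0$ and the flow, such that $T_h(2\Lambda_0)\ge T_*$ for all sufficiently small $h$.
\end{itemize}
\end{thm}

\begin{proof}
Let $[0,t^*)\subset[0,T_h(\Lambda))$ be the largest interval on which \eqref{A} holds and
\begin{equation}\label{J}
J(t):=h^{-2}\int_0^t\|\nabla e\|_{L^\infty}^2\,ds\le1 .
\end{equation}
Since $u(0)=0$, we have $t^*>0$. Until the end of Step 3, all times lie in $[0,t^*)$. By \eqref{Te},
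\begin{equation}\label{kap}
\int_0^t\kappa\,ds\lesssim t+J(t)\lesssim1 .
\end{equation}

\emph{Step 1: energy estimates.} Test \eqref{err} with $e$ and with $L_he$. Using (F3), $\|\nabla\beta\|_{L^\infty}\lesssim\kappa$ and Young's inequality, we find
\begin{align*}
\tfrac{d}{dt}\|e\|^2+\|e\|_{H^1}^2&\lesssim\kappa\,(h^4+\|e\|^2),\\
\tfrac{d}{dt}\|e\|_{H^1}^2+\|L_he\|^2&\lesssim\kappa\,(h^4+\|e\|_{H^1}^2).
\end{align*}
The initial error $e(0)=-z(0)$ satisfies $\|e(0)\|+h\|e(0)\|_{H^1}\lesssim h^2$. Gronwall's lemma and \eqref{kap} give, for $s\le t$,
\begin{align}
\|e(t)\|^2+\int_0^t\|e\|_{H^1}^2&\lesssim h^4,\label{g1}\\
\|e(t)\|_{H^1}^2+\int_s^t\|L_he\|^2&\lesssim h^4+\|e(s)\|_{H^1}^2.\label{g2}
\end{align}
Choosing $s=0$ gives $\|e(t)\|_{H^1}\lesssim h$. Averaging \eqref{g2} over $s\in(0,t)$ and using \eqref{g1} gives $\|e(t)\|_{H^1}^2\lesssim h^4/t$. Inserting this into \eqref{g2}, we obtain
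\begin{equation}\label{g3}
\|e(t)\|_{H^1}^2+\int_s^t\|L_he\|^2\lesssim h^4/s,\qquad 0<s\le t .
\end{equation}
In particular, by \eqref{Te}, Lemma~\ref{corr} and an inverse estimate,
\begin{equation}\label{g4}
\|u\|\lesssim h^2,\qquad \|\theta\|\lesssim h,\qquad \Theta(t)\lesssim ht^{-1/2}.
\end{equation}

\emph{Step 2: the initial layer.} The function $\Theta$ is Lipschitz in time, and $\Theta(0)=h$. By \eqref{udot},
\[
|\dot\Theta|\le2h^{-1}\|\dot u\|_{L^\infty}\le C_1h^{-2}\Theta .
\]
Put $t_0=h^2|\log h|/(2C_1)$. For $t\le t_0$ we get $\Theta(t)\le h^{1/2}$, and hence
\begin{equation}\label{layer}
J(t)\lesssim\int_0^t\kappa\le t_0h^{-1}\lesssim\eps^2,\qquad t\le t_0 .
\end{equation}

\emph{Step 3: removal of the a priori assumptions.} For $t\ge t_0$, \eqref{g4} gives $\Theta\lesssim ht_0^{-1/2}\lesssim\eps$. Theorem~\ref{H2}, \eqref{g1} and \eqref{g3} give the decisive bound
\begin{align*}
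J(t)-J(t_0)&\lesssim h^{-3}\Big(\int_{t_0}^t\|e\|_{H^1}^2\Big)^{1/2}\Big(\int_{t_0}^t\|L_he\|^2\Big)^{1/2}\\
&\lesssim h^{-3}\cdot h^2\cdot h^2t_0^{-1/2}\lesssim\eps .
\end{align*}
In two dimensions, $\|u\|_{L^\infty}^2\lesssim\|u\|(\|u\|+\|\nabla u\|_{L^\infty})$. Together with Step 2 and \eqref{g4}, this shows that on all of $[0,t^*)$
\begin{equation}\label{small}
\Theta\lesssim\eps,\qquad J\lesssim\eps,\qquad \calE\lesssim\eps h,\qquad \|u\|_{L^\infty}\lesssim\eps^{1/2}h .
\end{equation}
For small $h$, each inequality in \eqref{A} and \eqref{J} therefore holds with half of its right-hand side. By continuity, $t^*=T_h(\Lambda)$.

\emph{Step 4: proof of} (a). On a triangle $K$ of $\G_h$, we have $|d|\lesssim\max_K|u|+h^2$ and $|n_h-n|\lesssim\theta$. So \eqref{est1} and \eqref{est2} follow from \eqref{g4} and \eqref{small}. Next, $\dot Y_i=v(Y_i,t)+b_i$, and $\int_0^t|b_i|\lesssim h$ by \eqref{bh} and \eqref{kap}. Gronwall's lemma gives
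\begin{equation}\label{YZ}
|Y_i(t)-\Phi_t(X_i(0))|\lesssim h .
\end{equation}
Since $|X_i-Y_i|\le h$, this proves \eqref{est3}.

\emph{Step 5: proof of} (b). Take $\Lambda=2\Lambda_0$. For every edge,
\[
|\dot Y_{ij}|\lesssim h+\|b_h\|_{L^\infty}\lesssim h\kappa .
\]
By \eqref{kap}, \eqref{small} and \eqref{edge},
\[
|X_{ij}(t)-X_{ij}(0)|\le C_2h\,(t+\eps),\qquad t<T_h(2\Lambda_0),
\]
where $C_2$ depends only on $\Lambda_0$ and the flow. Choose $T_*\in(0,T]$ so small that changing the edge vectors of a $\Lambda_0$-regular triangle by at most $2C_2hT_*$ leaves it $\frac32\Lambda_0$-regular. Let $h$ be so small that $\eps\le T_*$.

Suppose that $T_h(2\Lambda_0)<T_*$. The velocities are bounded, so the polyhedra have a limit as $t\uparrow T_h(2\Lambda_0)$, and this limit is $\frac32\Lambda_0$-regular. The solution then continues with $2\Lambda_0$-regular polyhedra, which contradicts the definition of $T_h(2\Lambda_0)$.
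\end{proof}

\begin{rem}
The orders in \eqref{est1} are those of interpolation by flat triangles. Theorem~\ref{H2} is what closes the argument. With the inverse estimate alone, \eqref{g1} gives only $J\lesssim1$, with a constant that depends on the bound assumed in \eqref{J}.
\end{rem}

\section{Analysis of the stabilized scheme}\label{s4}

We keep the notation of Section~\ref{s3}, now for the solution of \eqref{S}.

\subsection{Stability of the continuous normal}

\begin{lem}\label{nu}
Under \eqref{A}, the field $f=\nu-I_hn$ satisfies
\begin{equation}\label{f}
\|f\|_{L^\infty}+h^{1/2}\|\nabla f\|_{L^\infty}\lesssim\Theta .
\end{equation}
If $c_0$ is small enough, then $|\nu_i|\ge\frac12$, and the scheme \eqref{S} satisfies \eqref{H}.
\end{lem}

\begin{proof}
By \eqref{Sa}, for all $\varphi\in S_h^3$,
\begin{equation}\label{feq}
h\,a_h(f,\varphi)+m_h(f,\varphi)=m_h(n_h-I_hn,\varphi)-h\,a_h(I_hn,\varphi).
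\end{equation}
Since $n_i=n(Y_i,t)$, the function $I_hn$ also interpolates $n|_\G$. Moreover, $\rho\lesssim\Theta$ by \eqref{A}. Hence \eqref{geo2} gives
\[
|a_h(I_hn,\varphi)-a(n,\varphi)|\lesssim\Theta\|\nabla\varphi\|_{L^1}\lesssim h^{-1}\Theta\|\varphi\|_{L^1}.
\]
An integration by parts gives $|a(n,\varphi)|\lesssim\|\varphi\|_{L^1}$. With \eqref{geo1}, the right-hand side of \eqref{feq} is therefore $\lesssim\Theta\|\varphi\|_{L^1}$. By the Hahn--Banach theorem it equals $m(g,\varphi)$ for some $g$ with $\|g\|_{L^\infty}\lesssim\Theta$.

Let $G-h\Delta_\G G=g$. The maximum principle, applied to each component, gives
\[
\|G\|_{L^\infty}+h\|\Delta_\G G\|_{L^\infty}\lesssim\Theta .
\]
The interior gradient estimate on balls of radius $h^{1/2}$ yields $\|\nabla G\|_{L^\infty}\lesssim h^{-1/2}\Theta$. Elliptic regularity yields $\|G\|_{H^2}\lesssim h^{-1}\Theta$. For $G_h=R_hG$, (F1) and (F2) then give
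\[
\|G-G_h\|\lesssim h\Theta,\qquad \|G_h\|_{L^\infty}+h^{1/2}\|\nabla G_h\|_{L^\infty}\lesssim\Theta .
\]
Here the bound on $\|G_h\|_{L^\infty}$ follows from an inverse estimate for $G_h-I_hG$.

The difference $\zeta=f-G_h$ satisfies
\begin{align*}
h\,a_h(\zeta,\varphi)+m_h(\zeta,\varphi)&=(1-h)\,m(G-G_h,\varphi)\\
&\quad+h(a-a_h)(G_h,\varphi)+(m-m_h)(G_h,\varphi).
\end{align*}
By \eqref{geo2} and $\|\rho\|\lesssim\calE\le h$, the right-hand side is $\lesssim h\Theta(\|\varphi\|+h^{1/2}\|\nabla\varphi\|)$. Choosing $\varphi=\zeta$ gives $\|\zeta\|+h^{1/2}\|\nabla\zeta\|\lesssim h\Theta$. An inverse estimate now proves \eqref{f}.

For small $c_0$ it follows that $|\nu_i|\ge\frac12$ and $|\bar\nu_i-n_i|\lesssim\Theta$. Thus
\[
|\dot X_i|\le|V_i|,\qquad |P_i\dot X_i|\lesssim\Theta|V_i| .
\]
With $Q_i=I-\bar\nu_i\otimes\bar\nu_i$, we also have
\[
|(\dot X_i-V_i)\cdot n_i|=|Q_iV_i\cdot Q_in_i|\lesssim\Theta\,(|P_iV_i|+\Theta|V_i|).
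\]
The bounds on $V$ in Lemma~\ref{vel} do not depend on the law of motion. They now imply \eqref{H}.
\end{proof}

\subsection{Error estimates}

\begin{thm}\label{mainS}
Let the flow be smooth on $[0,T]$. There are $\Lambda$, $C$ and $h_0>0$, depending only on $\Lambda_0$ and the flow, with the following property. For $h\le h_0$, the scheme \eqref{S} has a unique solution on $[0,T]$. Its polyhedra are $\Lambda$-regular, and the estimates \eqref{est} hold for all $t\in[0,T]$.
\end{thm}

\begin{proof}
Put $Z_i(t)=\Phi_t(X_i(0))$. The maps $\Phi_t$ form a compact family of diffeomorphisms. Hence there is $\Lambda_1\ge\Lambda_0$ such that, for small $h$, the polyhedron with vertices $Z_i(t)$ is $\Lambda_1$-regular for all $t\le T$. Take $\Lambda=2\Lambda_1$.

At $t=0$ condition \eqref{A} holds, so Lemma~\ref{nu} shows that the solution starts. By the same lemma, Steps 1--4 in the proof of Theorem~\ref{main} apply without change on $[0,T_h(\Lambda))$. It remains to show that the mesh does not degenerate.

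Write $\sigma_i=V_i\cdot\bar\nu_i$, so that $|\sigma_i|\lesssim h^{-1}\Theta$. By \eqref{bi},
\[
b_i=\sigma_iP_i\bar\nu_i+O(h^{-1}\Theta\|u\|_{L^\infty}),\qquad P_i\bar\nu_i=P_if_i/|\nu_i| .
\]
For an edge $ij$, \eqref{f} gives
\[
|P_i\bar\nu_i|\lesssim\Theta,\qquad |P_j\bar\nu_j-P_i\bar\nu_i|\lesssim h^{1/2}\Theta .
\]
Since $\bar\nu_i\cdot n_i=1+O(\Theta^2)$, \eqref{udot} gives $\sigma_i=\dot u_i-\partial_td(X_i,t)+O(h^{-1}\Theta^3)$. Hence
\[
|\sigma_j-\sigma_i|\lesssim\|\dot u\|_{L^\infty}+h+h^{-1}\Theta^3 .
\]
Combining these bounds, we obtain
\begin{equation}\label{db}
h^{-1}|b_j-b_i|\lesssim(h^{1/2}+\Theta^2)\,\kappa+\kappa^{1/2}\big(\|\dot u\|_{L^\infty}+h+h^{-1}\|u\|_{L^\infty}\big).
\end{equation}

We next estimate $\dot u$. For $t\le t_0$, \eqref{udot} and \eqref{layer} give $\int_0^t\|\dot u\|_{L^\infty}^2\lesssim\eps^2$. For $t>t_0$, Lemmas~\ref{corr} and \ref{erreq} and \eqref{Ee} give
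\[
\|\dot u\|\lesssim\|L_he\|+\kappa^{1/2}(h^2+\|e\|_{H^1}).
\]
By an inverse estimate, \eqref{kap} and \eqref{g3},
\[
\int_{t_0}^t\|\dot u\|_{L^\infty}^2\lesssim h^{-2}\cdot h^4/t_0\lesssim\eps^2 .
\]
Integrating \eqref{db} and using \eqref{kap}, \eqref{small} and the Cauchy--Schwarz inequality, we find
\begin{equation}\label{intb}
\int_0^t|b_j-b_i|\,ds\lesssim\eps^{1/2}h .
\end{equation}

Since $v$ is smooth, \eqref{YZ} implies
\[
\big|\tfrac{d}{dt}(Y_{ij}-Z_{ij})\big|\lesssim|Y_{ij}-Z_{ij}|+h^2+|b_j-b_i| .
\]
Gronwall's lemma, \eqref{intb}, \eqref{edge} and \eqref{small} yield
\[
|X_{ij}(t)-Z_{ij}(t)|\lesssim\eps^{1/2}h,\qquad t<T_h(\Lambda).
\]
For small $h$, the computed polyhedra are therefore $\frac32\Lambda_1$-regular and satisfy $|\nu_i|\ge\frac12$ up to $T_h(\Lambda)$. The velocities are bounded, so the solution extends to that time with the same properties. If $T_h(\Lambda)<T$, it extends further with $\Lambda$-regular polyhedra, which is a contradiction. Hence $T_h(\Lambda)=T$. Uniqueness follows from the smoothness of the right-hand side of \eqref{S}.
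\end{proof}

\section{Conclusions}\label{s5}

Dziuk's semidiscrete scheme with flat triangles converges with optimal orders for closed surfaces. This holds unconditionally on a time interval independent of $h$, and beyond it for as long as the mesh is regular and the flow is smooth. An element-wise stabilization of the normal removes the condition on the mesh. Both results rely on comparing a broken field with a continuous one. Two questions are left open here: the analysis of time discretizations, and whether the mesh of the unmodified scheme can degenerate, for arbitrarily small $h$, before the flow becomes singular.

\begin{thebibliography}{99}

\bibitem{BL} G. Bai and B. Li, \emph{A new approach to the analysis of parametric finite element approximations to mean curvature flow}, Found. Comput. Math. 24 (2024).

\bibitem{BDN} J. W. Barrett, K. Deckelnick and R. N\"urnberg, \emph{A finite element error analysis for axisymmetric mean curvature flow}, IMA J. Numer. Anal. 41 (2021).

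\bibitem{BGN} J. W. Barrett, H. Garcke and R. N\"urnberg, \emph{On the parametric finite element approximation of evolving hypersurfaces in $\mathbb R^3$}, J. Comput. Phys. 227 (2008), 4281--4307.

\bibitem{CPQ} H. Chen, A. K. Pani and W. Qiu, \emph{A mixed finite element scheme for biharmonic equation with variable coefficient and von K\'arm\'an equations}, arXiv:2005.11734.

\bibitem{DDE} K. Deckelnick, G. Dziuk and C. M. Elliott, \emph{Computation of geometric partial differential equations and mean curvature flow}, Acta Numer. 14 (2005), 139--232.

\bibitem{Dem} A. Demlow, \emph{Higher-order finite element methods and pointwise error estimates for elliptic problems on surfaces}, SIAM J. Numer. Anal. 47 (2009), 805--827.

\bibitem{Dz91} G. Dziuk, \emph{An algorithm for evolutionary surfaces}, Numer. Math. 58 (1991), 603--611.

\bibitem{Dz94} G. Dziuk, \emph{Convergence of a semi-discrete scheme for the curve shortening flow}, Math. Models Methods Appl. Sci. 4 (1994), 589--606.

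\bibitem{DE} G. Dziuk and C. M. Elliott, \emph{Finite element methods for surface PDEs}, Acta Numer. 22 (2013), 289--396.

\bibitem{EF} C. M. Elliott and H. Fritz, \emph{On approximations of the curve shortening flow and of the mean curvature flow based on the DeTurck trick}, IMA J. Numer. Anal. 37 (2017), 543--603.

\bibitem{HR} J. G. Heywood and R. Rannacher, \emph{Finite element approximation of the nonstationary Navier--Stokes problem. I}, SIAM J. Numer. Anal. 19 (1982), 275--311.

\bibitem{HPW} K. Hildebrandt, K. Polthier and M. Wardetzky, \emph{On the convergence of metric and geometric properties of polyhedral surfaces}, Geom. Dedicata 123 (2006), 89--112.

\bibitem{KLL} B. Kov\'acs, B. Li and C. Lubich, \emph{A convergent evolving finite element algorithm for mean curvature flow of closed surfaces}, Numer. Math. 143 (2019), 797--853.

\bibitem{Li21} B. Li, \emph{Convergence of Dziuk's semidiscrete finite element method for mean curvature flow of closed surfaces with high-order finite elements}, SIAM J. Numer. Anal. 59 (2021), 1592--1617; erratum by G. Bai and B. Li, ibid. 61 (2023).

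\bibitem{RS} R. Rannacher and R. Scott, \emph{Some optimal error estimates for piecewise linear finite element approximations}, Math. Comp. 38 (1982), 437--445.

\bibitem{YC} C. Ye and J. Cui, \emph{Convergence of Dziuk's fully discrete linearly implicit scheme for curve shortening flow}, SIAM J. Numer. Anal. 59 (2021).

\end{thebibliography}

\end{document}
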